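\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Almost anomalous dissipation for helical flows]{Almost anomalous dissipation for the helical Navier-Stokes equations with swirl and smooth forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
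We consider the vanishing viscosity limit of three-dimensional helical flows with arbitrarily small, nonzero helical swirl. We construct forces, bounded in $C^\infty$ uniformly in the viscosity $\nu$, for which the Navier-Stokes flow starting from rest dissipates at least $|\log\nu|^{-\sigma(\nu)}$ of energy in unit time. Here $\sigma(\nu)\to\infty$ as slowly as one likes. We also construct a smooth helical Euler flow, driven by one smooth force, whose $H^s$ norm blows up in finite time for every $s>0$. For that force the Navier-Stokes solutions obey no uniform Sobolev bound of positive order.
\end{abstract}

\maketitle

\section{Introduction}

We study an incompressible fluid of viscosity $\nu>0$, driven from rest by a force $f^\nu$ in $\cD=\real^2\times(\real/2\pi\mathbb Z)$:
\begin{equation}\label{ns}
\left\{
\begin{array}{l}
\partial_t u^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu+f^\nu,\\[1mm]
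\dv u^\nu=0,\qquad u^\nu(0,\cdot)=0.
\end{array}
\right.
\end{equation}
The case $\nu=0$ is the Euler system. A basic question about the limit $\nu\to0$ concerns the dissipated energy
\begin{equation}\label{diss}
\nu\int_0^1\|\nabla u^\nu\|_{L^2(\cD)}^2\,dt .
\end{equation}
If the forces converge in $C^\infty$ and the limiting Euler solution stays smooth, then \eqref{diss} is $\mathcal O(\nu)$. The zeroth law of turbulence predicts that \eqref{diss} may instead stay bounded away from zero, although the fluid is stirred only at large scales.

Bru\`e and De Lellis \cite{BD} obtained such anomalous dissipation with $\nu$-dependent forces bounded in $C^\alpha$, $\alpha<1$; see also \cite{BCCDS,Ch,CP}. In these examples a planar flow mixes the third velocity component, and the force acts directly at the small scales. It cannot be bounded in $C^1$, since the planar vorticity would then be bounded and the DiPerna-Lions theory would exclude the anomaly. The algebraic lower bounds of Jeong and Yoneda \cite{JY} use initial data that already contain small scales. We know of no earlier lower bound $\nu^\delta$ with $\delta<1$ for data and forces bounded in $C^\infty$.

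Helical flows, which are invariant under a screw motion, are a natural setting for this question. They are three-dimensional, yet globally regular for every $\nu>0$, by a theorem of Mahalov, Titi and Leibovich \cite{MTL}. Their inviscid behavior is governed by the \emph{helical swirl} $\eta$, the scalar product of the velocity with the generator of the screw motion. When $\eta=0$ the Euler equations have global solutions \cite{D,ET,BLL,JLN,GZ,DLN}. Jiu, Lopes Filho, Niu and Nussenzveig Lopes \cite{JLNN} treated the unforced inviscid limit for $H^1$ data with swirl of size $\mathcal O(\nu)$. They proved uniform bounds in $L^2_tH^1_{loc}$ and deduced subsequential convergence to a swirl-free Euler flow. They left open what happens when the swirl does not vanish.

We show that, under smooth forcing, an arbitrarily small swirl changes the picture completely. Theorem \ref{thm1} gives forces bounded in $C^\infty$ for which \eqref{diss} decays more slowly than any power of $\nu$. If the forces are only required to be bounded in a given $C^M$, the lower bound is a fixed power of $1/|\log\nu|$. Theorem \ref{thm2} gives one smooth force for which the Euler flow loses all Sobolev regularity in finite time. In particular its enstrophy blows up, and no estimate like that of \cite{JLNN} can hold. We do not prove the zeroth law itself: our lower bound tends to zero, and the forces in Theorem \ref{thm1} depend on $\nu$.

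The swirl acts on short waves as the density does in a stratified fluid. We stack waves of rapidly increasing frequency, each amplified from a negligible seed by the Rayleigh-Taylor instability of the one before. Such layered constructions are due to C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The idea of bringing the vorticity of a layer back to rest while its density gradient survives comes from C\'ordoba, La\'in-Sanclemente and Mart\'inez-Zoroa \cite{CLM}. Alp\"oge and Buckmaster \cite{AB} obtained blow-up for the Boussinesq system with a smooth force, and unforced blow-up for the Euler equations is the subject of \cite{OA,ABC,Ax}. The amplitude equations are those of short-wave stability theory \cite{CC,LH}, and the profile expansion is in the tradition of nonlinear geometric optics \cite{Che}.

Blow-up of the vorticity maximum does not in itself give a lower bound on \eqref{diss}, since the singular scales may carry very little energy. The point of this paper is to insert, in the viscous equations, a wave of frequency nearly $\nu^{-1/2}$ whose amplitude and volume are only logarithmically small. The construction is self-contained and uses none of the blow-up theorems above.

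Section 2 reduces the equations to the plane and states the results. Section 3 shows how to add one short wave to a given flow. In Section 4 we tune each wave so that it amplifies the next, and prove the theorems.

\section{Preliminaries and main results}

Points of $\cD$ are written $(x,z)$ with $x\in\real^2$, and vectors are written $u=(U,u_3)$. We put
\[
v^\perp=(-v_2,v_1),\quad \nabla^\perp=(-\partial_2,\partial_1),\quad N=1+x\cdot x,\quad \bxi=(-x^\perp,1).
\]
Let $R_\theta$ be the clockwise rotation by $\theta$ about the $z$-axis. A vector field $u$ and a function $p$ are \emph{helical} if
\[
u(R_\theta x,z+\theta)=R_\theta u(x,z),\qquad p(R_\theta x,z+\theta)=p(x,z).
\]
We identify them with their traces on $z=0$, which may be prescribed freely. Applied to a trace, $\nabla$ is the gradient in $x$. For fields supported in $|x|\le2$, the $C^j$ norms of a field and of its trace are equivalent. The $H^s(\cD)$ norm of a helical field controls the $H^s(\real^2)$ norm of its trace for $s\ge0$.

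We describe a helical field by
\begin{equation}\label{beta}
b=U+u_3x^\perp,\qquad \eta=u\cdot\bxi ,
\end{equation}
from which it is recovered as $u_3=(\eta+b\cdot x^\perp)/N$, $U=b-u_3x^\perp$. Write $D=\partial_t+b\cdot\nabla$, and denote the residual in the momentum equation by
\[
\cR(u,p)=\partial_tu+u\cdot\nabla u+\nabla p-\nu\Delta u .
\]

\begin{lem}\label{red}
For a helical pair $(u,p)$ we have $\dv u=\dv b$. The horizontal part of $\cR(u,p)$ and its scalar product with $\bxi$ are
\begin{equation}\label{res}
DU-u_3U^\perp+\nabla p-\nu(\Delta u)_{hor}\qquad\text{and}\qquad D\eta-\nu\,\bxi\cdot\Delta u .
\end{equation}
On traces, $\Delta$ is a second order operator with polynomial coefficients.
\end{lem}

\begin{proof}
Differentiating the symmetry relations gives $\partial_zp=x^\perp\cdot\nabla p$ and $\partial_zu=x^\perp\cdot\nabla u-(U^\perp,0)$. Thus the convective term is $b\cdot\nabla u-u_3(U^\perp,0)$. Its product with $\bxi$ is $b\cdot\nabla\eta+U\cdot b^\perp+u_3\,x\cdot U=b\cdot\nabla\eta$. The other assertions follow at once.
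\end{proof}

The two quantities in \eqref{res} determine $\cR(u,p)$. Any two functions $\psi,\eta$ on $\real^2$ define a divergence free helical field with $b=\nabla^\perp\psi$.

The next identity describes short waves. Define
\begin{equation}\label{grav}
\bg=\frac{2(b^\perp+\eta x)}{N^2},
\end{equation}
which will play the role of gravity. For a plane vector $e$, let
\[
\vartheta=\frac{e\cdot x^\perp}{N},\qquad m=e\cdot e-N\vartheta^2 .
\]
For real $x$ and $e$ we have $|e|^2/N\le m\le|e|^2$.

\begin{lem}\label{ident}
Suppose $De=(e\cdot\nabla)b$. Given functions $W,h$, let $v=(V,v_3)$ be the vector whose components \eqref{beta} are $(We,h)$, and set
\[
\cL_\xi=Dh+We\cdot\nabla\eta,\qquad \cL_{hor}=DV+W(e\cdot\nabla)U-v_3U^\perp-u_3V^\perp .
\]
Then $e\cdot\cL_{hor}+\vartheta\cL_\xi=D(mW)-(e\cdot\bg)h$.
\end{lem}

\begin{proof}
Let $\mathsf G=\mathrm{Id}-x^\perp\otimes x^\perp/N$. Then $U=\mathsf Gb-\eta x^\perp/N$, $V=W\mathsf Ge-hx^\perp/N$, $m=e\cdot\mathsf Ge$ and $v_3=h/N+\vartheta W$. We compute
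\begin{align*}
e\cdot DV&=D(mW)-\vartheta Dh-h\,e\cdot D(x^\perp/N)-W\,De\cdot\mathsf Ge,\\
e\cdot(e\cdot\nabla)U&=e\cdot\mathsf G\,De-\vartheta\,e\cdot\nabla\eta+\vartheta\,e\cdot(b^\perp+2u_3x),\\
e\cdot(v_3U^\perp+u_3V^\perp)&=v_3\,e\cdot(b^\perp+2u_3x).
\end{align*}
Hence $e\cdot\cL_{hor}+\vartheta\cL_\xi=D(mW)-h\,e\cdot\big[D(x^\perp/N)+(b^\perp+2u_3x)/N\big]$. The bracket equals $\bg$, because $|x|^2b^\perp=(x\cdot b)x^\perp-(b\cdot x^\perp)x$.
\end{proof}

\begin{defn}
A \emph{Kelvin wave} along a trajectory $\gamma(t)$ of $b$ is a solution $(e,H,Y)$ of
\begin{equation}\label{kelvin}
\dot e=(e\cdot\nabla)b,\qquad \dot H=-\frac{e\cdot\nabla\eta}{m}\,Y,\qquad \dot Y=(e\cdot\bg)H ,
\end{equation}
with the coefficients evaluated at $(t,\gamma(t))$. Its wave vector is $k=-e^\perp$.
\end{defn}

For $\nu>0$ and a smooth, compactly supported, helical force, \eqref{ns} has a unique global smooth solution of finite energy, and it is helical. Indeed, the helical Ladyzhenskaya inequality gives
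\[
\frac{d}{dt}\|\nabla u\|_{L^2}^2\le C\nu^{-3}\|u\|_{L^2}^2\|\nabla u\|_{L^2}^4+C\nu^{-1}\|f\|_{L^2}^2 ,
\]
as in \cite{MTL} and \cite[Section 3]{JLNN}. We can now state our results. The $C^j$ norms are taken in space and time.

\begin{thm}\label{thm1}
Let $\varepsilon>0$, and let $\sigma(\nu)$ be any function tending to infinity as $\nu\to0$. There exist $\nu_0>0$ and, for each $0<\nu\le\nu_0$, a smooth helical force $f^\nu$ supported in $(0,1)\times\{|x|\le2\}$ and a time $T_\nu<1$, such that
\begin{equation}\label{fbd}
\sup_{0<\nu\le\nu_0}\|f^\nu\|_{C^j}<\infty\qquad\text{for every } j,
\end{equation}
and the solution of \eqref{ns} satisfies
\begin{equation}\label{main}
\nu\int_0^{T_\nu}\|\nabla u^\nu\|^2_{L^2(\cD)}\,dt\ \ge\ |\log\nu|^{-\sigma(\nu)} .
\end{equation}
On $[0,T_\nu]$ the velocities are uniformly bounded and $|\eta^\nu|\le\varepsilon$.

If \eqref{fbd} is required only for $j\le M$, then $\sigma(\nu)$ may be replaced by $C(M+1)$, where $C$ is an absolute constant.
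\end{thm}

\begin{thm}\label{thm2}
Let $\varepsilon>0$. There exist a smooth helical force $f$ supported in $(0,1)\times\{|x|\le2\}$, a time $T_*<1$, and a smooth, bounded helical solution $u$ of \eqref{ns} on $[0,T_*)$ with $\nu=0$ and force $f$, with the following properties. It is supported in $|x|\le2$, it satisfies $|\eta|\le\varepsilon$, and for every $s>0$
\begin{equation}\label{blow}
\lim_{t\uparrow T_*}\|u(t)\|_{H^s(\cD)}=\infty,\qquad \int_0^{T_*}\|u(t)\|_{H^s(\cD)}^2\,dt=\infty .
\end{equation}
The Navier-Stokes solutions with the same force $f$ satisfy, for every $s>0$,
\[
\lim_{\nu\to0}\int_0^{T_*}\|u^\nu(t)\|_{H^s(\cD)}^2\,dt=\infty .
\]
\end{thm}

\section{Superposition of a short wave on a helical flow}

Fix $\nu\in[0,1]$. From now on $P$ is larger than a sufficiently large absolute constant. The letters $c,C$ denote positive absolute constants, and $C_j$ depends only on $j$. We write $A=P^{\pm C}$ to mean $P^{-C}\le|A|\le P^C$.

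\begin{defn}\label{conf}
A \emph{configuration of size $P$} consists of the following objects:
\begin{itemize}
\item an interval $I=[t^-,t^+]\subset(0,1)$, and a time $T\in I$ at distance at least $1/P$ from its endpoints;
\item a smooth helical pair $(u,p)$ on $[0,t^+]$, supported in $|x|\le2$, with $\dv u=0$ and $u(0)=0$;
\item a trajectory $\gamma$ of $b$ on $I$ with $|\gamma|\le1-1/P$, and a Kelvin wave $(e,H,Y)$ along it.
\end{itemize}
We require that:
\begin{enumerate}
\item[(a)] $b$ and $\eta$ extend holomorphically, with modulus at most $P$, to the $1/P$-neighborhood in $\mathbb C^3$ of the curve $\{(t,\gamma(t)):t\in I\}$;
\item[(b)] the fundamental matrix $F$ of the first equation in \eqref{kelvin}, with $F(t^-)=\mathrm{Id}$, satisfies $|F|\le P$, and $1/P\le|e(t^-)|\le P$;
\item[(c)] $H(T)=1$, $0<H\le P$, $|Y|\le PH$, and $H(t')\le PH(t)$ whenever $t'\le t$.
\end{enumerate}
\end{defn}

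No equation is imposed on $(u,p)$; the force will be its residual. Let $X(t,y)$ be the flow of $b$ with $X(t^-,y)=\gamma(t^-)+y$. We use the label $y$ as a spatial coordinate.

\begin{lem}\label{wave}
There are absolute constants $K_1<K_2<A_0$ such that the following holds, with $\rho=P^{-K_1}$ and $r=P^{-K_2}$. Consider a configuration of size $P$. For $t\in I$, the set $\{|y|\le6\rho\}$ lies within distance $1/P$ of $\gamma(t)$. Let $y_0=0$ or $y_0=(3\rho,0)$, and let $a\in\real$ and $\lambda>0$ satisfy
\begin{equation}\label{mu}
\mu:=|a|+\lambda^{-1}+\nu\lambda^2\le P^{-A_0},\qquad \lambda|a|\ge P^{A_0}.
\end{equation}
Then there is a smooth helical pair $(u',p')$ on $[0,t^+]$, with $\dv u'=0$ and support in $\{t\ge t^-,\ |y-y_0|\le\rho\}$, which has the following properties.
\begin{enumerate}
\item[(1)] We have $|u'|\le|a|P^C$, and $f'=\cR(u+u',p+p')-\cR(u,p)$ satisfies, for all $j$,
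\begin{equation}\label{force}
\|f'\|_{C^j}\le C_j\Big(a^2P^{C(j+1)}+(\lambda P)^{C(j+1)}\big(H(t^-)+e^{-P/5}\big)\Big).
\end{equation}
\item[(2)] For $|t-T|\le r$ there are a disc $B_t$ and a vector $\zeta_t$ with $|\zeta_t|\le P^C/\lambda$, such that $B_t$ and $B_t+\zeta_t$ lie in $\{|y-y_0|\le\rho\}$ and
\begin{equation}\label{lower}
\|(\eta+\eta')(t,\cdot+\zeta_t)-(\eta+\eta')(t,\cdot)\|_{L^2(B_t)}\ge|a|P^{-C}.
\end{equation}
\item[(3)] Let $y_0=0$, and let $\tilde\gamma$ be the trajectory of $b+b'$ with $\tilde\gamma(T)=\gamma(T)$. For $|t-T|\le r$, the functions $\tilde\gamma-\gamma$, $b'(t,\tilde\gamma(t))$, $\eta'(t,\tilde\gamma(t))$ and their first time derivatives are $\mathcal O(|a|P^C)$. At $(t,\tilde\gamma(t))$,
\begin{equation}\label{grad}
\begin{split}
\nabla b'&=\lambda a\,\frac Ym\,e\otimes k+\mathcal O(P^C\lambda|a|\mu),\\
\nabla\eta'&=\lambda aHk+\mathcal O(P^C\lambda|a|\mu),
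\end{split}
\end{equation}
where $e,k,m,H,Y$ are those of the given Kelvin wave. Moreover $b'$ and $\eta'$ extend holomorphically, with modulus at most $1$, to the $(\lambda P^C)^{-1}$-neighborhood of this part of the curve $(t,\tilde\gamma(t))$.
\end{enumerate}
The constants $C$ do not depend on $A_0$. For fixed $P,a,\lambda$, the pair $(u',p')$ depends continuously on the configuration.
\end{lem}

\begin{proof}
{\bf Step I.} \emph{Coordinates.} Since $\det F=1$, we have $|F^{-1}|\le P$. Write $X=\gamma+Fw$. By (a) and Cauchy's estimates, $\dot w=\mathcal O(P^C|w|^2)$. Therefore $X$ is holomorphic for complex $(t,y)$ with $|y|,\dist(t,I)\le P^{-C}$, and $X-\gamma=\mathcal O(P^C|y|)$. The map $y\mapsto X(t,y)$ has a holomorphic inverse there, and both maps have first derivatives bounded by $P^C$.

Let $\varphi=k(t^-)\cdot y$, so that $D\varphi=0$. Extend $k$ and $e$ off the trajectory by $k=\nabla\varphi$ and $e=k^\perp$. As the flow preserves area, $e=(\partial_yX)\,e(t^-)$, and so $De=(e\cdot\nabla)b$. After shrinking the domain, $k\cdot k$, $m$ and $N$ are of size $P^{\pm C}$. All coefficients below are then holomorphic and, with their first derivatives, bounded by $P^C$.

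{\bf Step II.} \emph{Profile equations.} Let $Z=(h,W,\Pi)$ be a function of $(t,y,\theta)$ which is $2\pi$-periodic with mean zero in $\theta$. Let $\partial_\theta^{-1}$ denote the primitive with mean zero, and put $\Psi=\partial_\theta^{-1}W$. We seek
\begin{equation}\label{ansatz}
\eta'=h,\qquad \psi'=\lambda^{-1}\Psi,\qquad p'=\lambda^{-1}\partial_\theta^{-1}\Pi,
\end{equation}
evaluated at $\theta=\lambda\varphi$. On profiles, $D$ becomes $\partial_t$ and the gradient becomes $\nabla+\lambda k\partial_\theta$, where $\nabla$ is the gradient in $x$ at fixed $\theta$. Thus $b'=We+\lambda^{-1}\nabla^\perp\Psi$. Since $e\cdot k=0$,
\begin{equation}\label{null}
b'\cdot(\nabla+\lambda k\partial_\theta)=We\cdot\nabla+(k\cdot\nabla^\perp\Psi)\,\partial_\theta+\lambda^{-1}\nabla^\perp\Psi\cdot\nabla .
\end{equation}
No positive power of $\lambda$ appears in \eqref{null}.

Let $\cE_{hor}$ and $\cE_\xi$ be the profiles of the increments of the two quantities in \eqref{res}. Lemma \ref{ident} gives
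\begin{equation}\label{prof}
\big(\cE_\xi,\ e\cdot\cE_{hor}+\vartheta\cE_\xi,\ k\cdot\cE_{hor}\big)=LZ+\cN(Z),
\end{equation}
where
\[
LZ=\big(\partial_th+(e\cdot\nabla\eta)W,\ \ \partial_t(mW)-(e\cdot\bg)h,\ \ (k\cdot k)\Pi+k\cdot\cL_{hor}\big).
\]
The left side of \eqref{prof} determines $\cE_{hor}$ and $\cE_\xi$, with a loss of at most $P^C$.

The remainder $\cN$ is a finite sum of linear and quadratic terms. Their coefficients are independent of $\theta$, and they involve at most four derivatives of $Z$ or $\partial_\theta^{-1}Z$. The linear terms come from the $\lambda^{-1}$ corrections and from the viscosity, so their coefficients are $\mathcal O(P^C(\lambda^{-1}+\nu\lambda^2))$. By \eqref{null}, the coefficients of the quadratic terms are $\mathcal O(P^C)$. Only the quadratic terms contribute to the mean in $\theta$. Let $\cN^\circ$ be $\cN$ minus this mean.

{\bf Step III.} \emph{The linear problem.} The first two components of $LZ=0$ form the system \eqref{kelvin} for $(h,mW)$ along the trajectory with label $y$. Let $\Phi(t,t';y)$ be its propagator. We claim that, for $t'\le t$ in $I$,
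\begin{equation}\label{prop}
|\Phi(t,t';0)|\le P^C\frac{H(t)}{H(t')}.
\end{equation}
If $(h,\Upsilon)$ is another solution at $y=0$, the Wronskian $\omega=H\Upsilon-Yh$ is constant, and
\[
\frac{d}{dt}\frac hH=-\frac{e\cdot\nabla\eta}{m}\,\frac{\omega}{H^2},\qquad \Upsilon=\frac{\omega+Yh}{H}.
\]
By (c), $|\omega|\le P^CH(t')\,|(h,\Upsilon)(t')|$ and $H\ge H(t')/P$ on $[t',t]$. This proves \eqref{prop}.

The coefficients at $y$ and at $0$ differ by $\mathcal O(P^C|y|)$. So, for $K_1$ large and complex $|y|\le6\rho$, Duhamel's formula and Gronwall's lemma give
\begin{equation}\label{prop2}
|\Phi(t,t';y)-\Phi(t,t';0)|\le P^C|y|\frac{H(t)}{H(t')}.
\end{equation}
Let $(H,Y)(t,y)$ be the solution with initial value $(H,Y)(t^-)$. Increasing $K_1$, we may assume $|H(t,y)-H(t)|\le H(t)/10$. This fixes $\rho$.

Let $B$ be the real disc $|y-y_0|\le\rho$. For $0<r'\le2r$ define
\[
\Omega_{r'}=\{\dist(t,I)<r',\ \dist(y,B)<r',\ |\mathrm{Im}\,\theta|<r'\}.
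\]
For holomorphic $Z$ put $\|Z\|_{r'}=\sup_{\Omega_{r'}}|Z|/\varpi$, with the weight
\[
\varpi=H(\hat t)\exp\big(-P\,|\mathrm{Re}\,y-y_0|^2/\rho^2\big),
\]
where $\hat t$ is the point of $I$ closest to $t$. Note that $\varpi\le P$ and $|\dot H|\le P^CH$. Let $E(y)=\exp(-P(y-y_0)\cdot(y-y_0)/\rho^2)$. We choose $K_2$ so large that, over distances at most $4r$, the weight changes by a factor at most $11/10$ and the propagator is bounded by $2$. We may also assume $|E|\le2|E(\mathrm{Re}\,y)|$ on $\Omega_{2r}$.

By Cauchy's estimate, a derivative costs a factor $C/\delta$ when $r'$ is reduced by $\delta$. Let $L^{-1}$ be the right inverse of $L$ for which $h$ and $W$ vanish at $t^-$. We obtain $(h,mW)$ from Duhamel's formula, integrating along $[t^-,\hat t]$ and then along $[\hat t,t]$. We then read off $\Pi$ from the third equation. By \eqref{prop}, \eqref{prop2} and Step II,
\begin{align}
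\|L^{-1}Z\|_{r'-\delta}&\le P^C\delta^{-1}\|Z\|_{r'},\label{e1}\\
\|\cN^\circ(Z)-\cN^\circ(\tilde Z)\|_{r'-\delta}&\le P^C\delta^{-4}\big(\mu+\|Z\|_{r'}+\|\tilde Z\|_{r'}\big)\|Z-\tilde Z\|_{r'}.\label{e2}
\end{align}

{\bf Step IV.} \emph{Iteration.} Let $Z_0$ be the solution of $LZ_0=0$ with
\[
(h_0,mW_0)=a\,E(y)\,(H,Y)(t,y)\sin\theta .
\]
Then $\|Z_0\|_r\le|a|P^C$. Let $J=\lceil P\rceil$, $\delta=r/(8J)$ and $r_i=r-2i\delta$, and define
\[
Z_{i+1}=Z_0-L^{-1}\cN^\circ(Z_i),\qquad 0\le i<J .
\]
Since $\delta^{-1}\le P^C$, estimates \eqref{e1} and \eqref{e2} give by induction
\[
\|Z_{i+1}-Z_i\|_{r_{i+1}}\le|a|P^C(P^C\mu)^{i+1},
\]
with $C$ independent of $i$. Here we take $A_0$ so large that $P^C\mu\le e^{-2}$. Hence $Z=Z_J$ satisfies
\begin{equation}\label{close}
\|Z-Z_0\|_{r/2}\le|a|P^C\mu .
\end{equation}
The oscillating part of \eqref{prof} equals $\cN^\circ(Z_J)-\cN^\circ(Z_{J-1})$, which is at most $e^{-P}$ on $\Omega_{r/2}$. The mean of \eqref{prof} is at most $a^2P^C$ there.

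{\bf Step V.} \emph{Localization.} Multiply the three functions in \eqref{ansatz} by a cutoff $\chi(t,y)$, obtained by rescaling fixed smooth functions. It vanishes for $t\le t^-$ and for $|y-y_0|\ge\rho$, and it equals $1$ when $t\ge t^-+r$ and $|y-y_0|\le\rho/2$. This defines $(u',p')$. Clearly $|u'|\le|a|P^C$, and the construction is continuous in the configuration.

Where $\chi=1$, the field $f'$ is the sum of the two parts found in Step IV. The mean does not depend on $\theta$, so $j$ derivatives of it cost only $C_jP^{Cj}$. For the oscillating part they cost $C_j(\lambda P)^{Cj}$. On the rest of the support, $\varpi\le2H(t^-)+e^{-P/5}$, so there all derivatives of $u'$ and $p'$ are bounded by the second term in \eqref{force}. This proves (1).

For $|t-T|\le r$ and $|y-y_0|\le r$, \eqref{close} gives
\[
\eta'=a\big(\mathcal A\sin\lambda\varphi+\mathcal O(P^C\mu)\big),\qquad \mathcal A=E(y)H(t,y)\in[1/2,2].
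\]
Let $\zeta_t=\pi k/(\lambda|k|^2)$, with $k$ evaluated at $y_0$. Let $B_t$ be a disc of radius $P^{-C'}$ about $X(t,y_0)$, where $C'$ is a large absolute constant. On $B_t$, translation by $\zeta_t$ increases $\lambda\varphi$ by $\pi+\mathcal O(P^{C-C'})$. So it changes $\eta'$ by $-2a\mathcal A\sin\lambda\varphi$, up to an error of at most $|a|/100$. The average of $\sin^2\lambda\varphi$ over $B_t$ is at least $1/4$. The same translation changes $\eta$ by at most $P^C/\lambda\le|a|/100$. This proves (2).

Finally, along $\tilde\gamma$ we have
\[
\dot y=\mathcal O(|a|P^C),\qquad \frac{d}{dt}(\lambda\varphi)=k\cdot\nabla^\perp\Psi=\mathcal O(|a|P^C).
\]
Thus $y$ and $\theta=\lambda\varphi$ remain $\mathcal O(|a|P^C)$, and $\chi=1$ near the curve. The bounds on the time derivatives follow from \eqref{null}. Moreover $\nabla b'=\lambda\,\partial_\theta W\,e\otimes k+\mathcal O(|a|P^C)$ and $\nabla\eta'=\lambda k\,\partial_\theta h+\mathcal O(|a|P^C)$, so \eqref{grad} follows from \eqref{prop2} and \eqref{close}. At complex points within $(\lambda P^C)^{-1}$ of the curve, $(t,y,\lambda\varphi)\in\Omega_{r/2}$. This gives the holomorphic extension and proves (3).
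\end{proof}

\section{Proof of main results}

The first term in \eqref{force} does not involve $\lambda$. The second is negligible as long as $\log\lambda$ is much smaller than both $P$ and $\log(1/H(t^-))$. We therefore need configurations of arbitrarily large size whose Kelvin wave is amplified by a factor $\exp(P^c)$.

A wave produces a large swirl gradient, which can amplify the next wave. It also produces a large shear, which hinders the amplification. We arrange that the shear, which is proportional to $Y$, has a nearly double zero. This is done by shooting with one parameter.

\begin{defn}
A \emph{tuned family of size $P$} is a family of configurations of size $P$, depending continuously on a parameter $\tau$ in a compact interval $\Sigma$, such that:
\begin{enumerate}
\item[(d)] the function $\Gamma=e\cdot\bg$ along $\gamma$ satisfies $\Gamma(T)=0$ and $|\dot\Gamma(T)|\ge1/P$, and $|\bg(T,\gamma(T))|\ge1/P$;
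\item[(e)] $Y(T)\ge1/P$ at one endpoint of $\Sigma$, and $Y(T)\le-1/P$ at the other.
\end{enumerate}
\end{defn}

The tuning is governed by a model equation. Let
\[
\Theta(s)=s^2(3-s),\qquad Q=\Theta\Theta''=6s^2(1-s)(3-s),\qquad s_*=\tfrac12(3-\sqrt3).
\]
Then $Q'>0$ on $(0,s_*)$ and $Q'<0$ on $(s_*,1]$. Also $Q(1/8)<1/4$ and $Q(s_*)>2$. For $1/4\le\Lambda^2\le Q(s_*)$, let $s_\Lambda\in[s_*,1)$ be the point at which $Q=\Lambda^2$.

\begin{lem}\label{ode}
There are $c>0$ and $\Lambda_+>1/2$, with $\Lambda_+^2<Q(s_*)$, such that the following holds. Let $1/2\le\Lambda\le\Lambda_+$, and let $(H,\cY)$ solve
\begin{equation}\label{model}
H'=\cY/\Theta^2,\qquad \cY'=(\Lambda^2-Q)H
\end{equation}
on $[1/10,1]$, with $H,\cY\ge0$ and $H+\cY=1$ at $s=1/10$. Then $c\le H\le1/c$ on $[1/8,1]$. Moreover $\cY(s_\Lambda)\le-c$ if $\Lambda=1/2$, and $\cY(s_\Lambda)\ge c$ if $\Lambda=\Lambda_+$.
\end{lem}

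\begin{proof}
The initial data form a compact set, so it is enough to prove strict inequalities. The function $\Xi=\Theta H$ satisfies
\[
\Xi''=\Lambda^2\,\Xi/\Theta^2,\qquad \cY=\Theta\,\Xi'-\Theta'\,\Xi .
\]
Initially $\Xi\ge0$ and $\Xi'>0$. Hence $\Xi>0$, and so $H>0$, on $(1/10,1]$.

If $\Lambda^2=Q(s_*)$, then $\cY'>0$ on $(1/10,s_*)$, so $\cY(s_*)>0$. By continuity, $\cY(s_\Lambda)>0$ for some slightly smaller $\Lambda=\Lambda_+$.

If $\Lambda=1/2$, then $\Lambda^2/\Theta^2\le1/(16s^4)$. The function $\Xi_1=s\sinh\big((10-1/s)/4\big)$ solves $\Xi_1''=\Xi_1/(16s^4)$ and vanishes at $1/10$. The Wronskian $\Xi'\Xi_1-\Xi\,\Xi_1'$ is initially nonpositive, and it is nonincreasing. Therefore
\[
\frac{\Xi'(1)}{\Xi(1)}\le1+\frac14\coth\frac94<\frac32=\frac{\Theta'(1)}{\Theta(1)},
\]
that is, $\cY(1)<0$. Since $\cY$ increases on $[s_\Lambda,1]$, we conclude that $\cY(s_\Lambda)<0$.
\end{proof}

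The next lemma is the inductive step.

\begin{lem}\label{step}
Consider a tuned family of size $P$. Let $\lambda\ge\exp((\log P)^2)$ and $\nu\le\lambda^{-3}$. Apply Lemma \ref{wave} with $y_0=0$ and $a=\pm\lambda^{-2/3}$, for a suitable sign. Then, for $\tau$ in a compact subinterval of $\Sigma$, the pairs $(u+u',p+p')$ and the trajectories $\tilde\gamma$ belong to a tuned family of size $\lambda^2$. Its time interval is $[T-d,T]$, with $d\le r/2$, and its Kelvin wave satisfies
\begin{equation}\label{seed}
\tilde H(T-d)\le\exp(-\lambda^{1/25}).
\end{equation}
On this interval, the disc of radius $\lambda^{-2}$ about $\tilde\gamma(t)$ lies in $\{|y|\le\rho\}$.
\end{lem}

\begin{proof}
Tildes refer to the new flow. Every fixed power of $P$ is smaller than every fixed positive power of $\lambda$. In particular \eqref{mu} holds, and $\mu\le3\lambda^{-2/3}$.

{\bf Step I.} \emph{Choice of the parameter.} Let $n(t)$ solve the first equation of \eqref{kelvin} along $\gamma$, with $n(T)=k(T)/|k(T)|^2$. Then $k\cdot n=1$ and $k\cdot e=0$ at all times. Set
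\[
m_0=m(T),\qquad \kappa=\dot\Gamma(T),\qquad q=n(T)\cdot\bg(T,\gamma(T)).
\]
By (d), $\bg=qk$ at time $T$. So $m_0$, $\kappa$ and $q$ are all $P^{\pm C}$, and their signs do not depend on $\tau$. Choose the sign of $a$ so that $G=\lambda a$ satisfies $Gq<0$. Note that $|G|=\lambda^{1/3}$.

By (e), the continuous function
\[
\tau\longmapsto-\frac{Y(T)}{\kappa}\Big(\frac{|G|\kappa^2}{9m_0|q|}\Big)^{1/2}
\]
is negative at one end of $\Sigma$ and greater than $2$ at the other. We restrict $\tau$ to a subinterval which this function maps onto $[1/\Lambda_+,2]$, with endpoints going to endpoints. Call its value $1/\Lambda$. Define $d>0$ and $\alpha_0$ by
\[
Y(T)=-\frac{\kappa d^2}{2},\qquad \alpha_0=\frac{G\kappa d^3}{6m_0}.
\]
Then
\begin{equation}\label{rel}
\frac{|Gq|d^2}{m_0\alpha_0^2}=\Lambda^2,\quad \alpha_0\kappa d=-\frac{6q}{\Lambda^2},\quad d=\lambda^{-1/12}P^{\pm C},\quad \alpha_0d=P^{\pm C}.
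\end{equation}
We write $t=T+d(s-1)$ with $0\le s\le1$. Below, $o(1)$ stands for $\mathcal O(P^Cd)$.

{\bf Step II.} \emph{The new coefficients.} By Taylor's formula, $H=1+o(1)$, and
\[
\Gamma=\kappa d(s-1)+\mathcal O(P^Cd^2),\qquad \partial_s\Gamma=\kappa d+\mathcal O(P^Cd^2).
\]
Since $\dot Y=\Gamma H$, we get $Y=\frac12\kappa d^2(s^2-2s)+\mathcal O(P^Cd^3)$. The shear $S=GY/m$ therefore satisfies
\[
d\,S=-\alpha_0\Theta'(s)+\mathcal O(P^C).
\]
By Lemma \ref{wave}(3),
\begin{align*}
\nabla\tilde b(t,\tilde\gamma)&=\nabla b(t,\gamma)+S\,e\otimes k+\mathcal O(P^C\lambda^{-1/3}),\\
\nabla\tilde\eta(t,\tilde\gamma)&=GHk+\mathcal O(P^C),
\end{align*}
and $\tilde\bg(t,\tilde\gamma)-\bg(t,\gamma)$ is $\mathcal O(P^C\lambda^{-2/3})$ together with its time derivative.

Write $\tilde e=\alpha e+\beta n$. The first equation of \eqref{kelvin} for the new flow becomes $\dot\alpha=S\beta$, $\dot\beta=0$, up to a matrix of size $P^C\lambda^{-1/3}$. The unperturbed propagator is bounded by $P^C/d$, and the interval has length $d$. By Gronwall's lemma, the full propagator is also bounded by $P^C/d$. We choose $\alpha=0$ and $\beta=1$ at $s=0$, and obtain
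\[
\partial_s\beta=o(1),\qquad \partial_s\alpha=-\alpha_0\Theta'+\mathcal O(P^C),\qquad \alpha=-\alpha_0\Theta+\mathcal O(P^Cs).
\]
Consequently
\begin{equation}\label{coef}
\tilde e\cdot\nabla\tilde\eta=G(1+o(1)),\qquad \tilde m=m_0\alpha_0^2(\Theta^2+o(1)),
\end{equation}
and $\tilde m\le P^C$ for $s\le\sqrt d$. Also $\tilde\Gamma=\alpha\Gamma+\beta\,n\cdot\bg+o(1)$. Since $Q=6(1-s)\Theta$, the second relation in \eqref{rel} gives
\begin{equation}\label{gam}
\tilde\Gamma=q\big(1-Q/\Lambda^2+o(1)\big)\qquad\text{in } C^1([0,1]).
\end{equation}
So $\tilde\Gamma$ has exactly one zero near $s_\Lambda$. It lies at $s_\Lambda+o(1)$, it is simple, and it depends continuously on $\tau$. Let $\tilde T$ be the corresponding time. Then $|d\tilde\Gamma/dt|\ge c|q|/d$ at $\tilde T$, and $\tilde T$ is at distance at least $cd$ from the ends of $[T-d,T]$.

{\bf Step III.} \emph{The new Kelvin wave.} Solve the last two equations of \eqref{kelvin} with $\tilde H>0$ and $\tilde Y=0$ at $s=0$. Put $\cY=-Gd\,\tilde Y/(m_0\alpha_0^2)$. By \eqref{rel}, \eqref{coef} and \eqref{gam},
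\begin{equation}\label{exact}
\partial_s\tilde H=(1+o(1))\frac{m_0\alpha_0^2}{\tilde m}\,\cY,\qquad \partial_s\cY=(\Lambda^2-Q+o(1))\tilde H .
\end{equation}
On $[0,1/8]$ both coefficients are positive, so $\tilde H$ and $\cY$ are nondecreasing. On $[0,\sqrt d]$ the first coefficient is at least $P^{-C}d^{-2}$ and the second is at least $c$. Hence
\begin{equation}\label{amp}
\tilde H|_{s=\sqrt d}\ \ge\ \cosh\big(P^{-C}d^{-1/2}\big)\,\tilde H|_{s=0}.
\end{equation}

On $[1/10,1]$, system \eqref{exact} is an $o(1)$ perturbation of \eqref{model}. Normalize $\tilde H+\cY=1$ at $s=1/10$. By Lemma \ref{ode}, $\tilde H$ is bounded above and below by absolute constants on $[1/8,1]$. Moreover, the values of $\cY$ at time $\tilde T$ for the two extreme parameters have opposite signs and modulus at least $c$.

Now divide the solution by $\tilde H(\tilde T)$. Then $\tilde H\le C$, and $\tilde H(t')\le C\tilde H(t)$ for $t'\le t$. Integrating $\dot{\tilde Y}=\tilde\Gamma\tilde H$ gives $|\tilde Y|\le P^C\tilde H$. This proves (c) with size $\lambda^2$. Since $m_0\alpha_0^2/(Gd)=dP^{\pm C}$, we also obtain (e). Estimate \eqref{seed} follows from \eqref{amp}, because $d^{-1/2}=\lambda^{1/24}P^{\pm C}$.

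Conditions (b) and (d) follow from Step II, as $|\tilde\bg|\ge1/(2P)$ along $\tilde\gamma$. Condition (a), the bound $|\tilde\gamma|\le1-\lambda^{-2}$ and the last assertion of the lemma follow from Lemma \ref{wave}(3).
\end{proof}

To start the induction we use an explicit flow without swirl. Write $t_0=t-1/2$. Let $\chi_0$ be a smooth function supported in $(0,1)\times\{|x|<2\}$ and equal to $1$ near $[1/4,3/4]\times\{|x|\le1\}$. Define $(u_0,p_0)$ by
\[
\psi_0=-\chi_0(t,x)(x_2+t_0x_1),\qquad \eta_0=0,\qquad p_0=0 .
\]
Take $I=[1/4,3/4]$, $T=1/2$ and $\gamma=(t_0,-t_0^2/2)$. Near $\gamma$ we have $b=(1,-t_0)$ and $\bg=2(t_0,1)/N^2$. Take
\[
e=(1,0),\qquad H=1,\qquad Y=\tau+\int_{1/2}^t\Gamma\,dt',\qquad \tau\in[-1,1].
\]
Since $\Gamma=2t_0/N^2$, this is a tuned family of size $P_1$ for every large $P_1$. We fix $P_1$, large in terms of $\varepsilon$, and define
\begin{equation}\label{seq}
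\lambda_n=\exp\big((\log P_n)^2\big),\qquad P_{n+1}=\lambda_n^2 .
\end{equation}

As long as $\nu\le\lambda_n^{-3}$, Lemma \ref{step} adds a wave $u_n'$ to the $n$-th family and produces the next one, of size $P_{n+1}$. We attach the index $n$ to the objects of the $n$-th family. The intervals $\Sigma_n$ are nested. So are the intervals $I_n$, and the right endpoint of $I_{n+1}$ is $T_n$.

Let $f_n'$ be the force increment caused by $u_n'$. Let $\chi_n(t)$ be a rescaled cutoff, equal to $1$ for $t\le T_n$ and to $0$ for $t\ge T_n+1/P_n$. For $n\ge2$, \eqref{seed} reads $H_n(t_n^-)\le\exp(-P_n^{1/50})$. Hence, by \eqref{force}, any wave added to the $n$-th family with frequency $\lambda\le\exp(P_n^{1/100})$ satisfies
\begin{equation}\label{fn}
\|\chi_nf'\|_{C^j}\le C_j\big(a^2P_n^{C(j+1)}+P_n^{-1}\big).
\end{equation}
In particular,
\begin{equation}\label{sum}
\|\chi_nf_n'\|_{C^j}\le C_j/P_n\quad(n\ge2),\qquad |u_n'|\le1/P_n\quad(n\ge1).
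\end{equation}
These bounds persist if $\lambda_n$ is replaced by any larger frequency up to $\exp(P_n^{1/100})$. The first increment $\chi_1f_1'$ is bounded in each $C^j$ by a constant depending only on $j$ and $P_1$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\nu$ be small and $\ell=|\log\nu|$. Let $n_*\ge2$ be the largest index with $\lambda_{n_*}\le\ell^{50}$. Then
\[
\ell^{50}<\lambda_{n_*+1}=\exp\big(4(\log P_{n_*})^4\big)\le\exp\big(P_{n_*}^{1/100}\big),
\]
so we may replace $\lambda_{n_*}$ by $\ell^{50}$. Since $\nu\le\ell^{-150}$, we can apply Lemma \ref{step} $n_*$ times. We reach a tuned family of size $P=P_{n_*+1}=\ell^{100}$, and we fix any one of its configurations.

Let $A$ be a large number with $A\le\log P$. We add one last wave by Lemma \ref{wave}, with
\[
y_0=0,\qquad a=P^{-A},\qquad \lambda=(\nu P^A)^{-1/2}.
\]
Condition \eqref{mu} holds if $A\ge A_0+1$, and $\log\lambda\le\ell=P^{1/100}$. Give this wave the index $n_*+1$, and set
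\[
f^\nu=\cR(u_0,p_0)+\sum_{n=1}^{n_*+1}\chi_nf_n',\qquad T_\nu=T_{n_*+1}.
\]
On $[0,T_\nu]$ all the $\chi_n$ equal $1$. There $u_0+\sum_nu_n'$ is a smooth solution of \eqref{ns}, so it equals $u^\nu$ by uniqueness. By \eqref{sum} and Lemma \ref{wave}(1), it is uniformly bounded, and its swirl is at most $C\sum_n1/P_n\le\varepsilon$. By \eqref{fn} and \eqref{sum},
\begin{equation}\label{ffinal}
\|f^\nu\|_{C^j}\le C(j,P_1)\big(1+P^{C(j+1)-2A}\big).
\end{equation}

For $T_\nu-r\le t\le T_\nu$, estimate \eqref{lower} implies $\|\nabla\eta^\nu(t)\|_{L^2(|x|\le2)}\ge\lambda aP^{-C}$. On this disc $|\nabla\eta^\nu|\le C(|\nabla u^\nu|+|u^\nu|)$, and $u^\nu$ is bounded. Since $r=P^{-K_2}$, we find for large $A$ that
\[
\nu\int_0^{T_\nu}\|\nabla u^\nu\|_{L^2(\cD)}^2\,dt\ge\nu\lambda^2a^2P^{-C}=P^{-3A-C}\ge\ell^{-400A}.
\]

Choose $A=\min\{\sigma(\nu)/400,\log P\}$. This gives \eqref{main}. Since $A\to\infty$ as $\nu\to0$, and $P$ is bounded when $\nu$ is bounded away from zero, \eqref{ffinal} gives \eqref{fbd}. For the last assertion, take $A$ to be a large absolute multiple of $M+1$.
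\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\nu=0$. The induction then continues indefinitely with the sequence \eqref{seq}. Fix $\tau\in\bigcap_n\Sigma_n$. The intervals $I_n$ shrink to a time $T_*$, which is interior to each of them.

For each $n\ge2$, apply Lemma \ref{wave} a second time to the $n$-th configuration, with
\[
y_0=(3\rho_n,0),\qquad a=P_n^{-\log P_n},\qquad \lambda=\exp\big(P_n^{1/100}\big).
\]
Call the resulting wave $\hat u_n$ and its force increment $\hat f_n$. By Lemmas \ref{wave} and \ref{step}, the wave $u_n'$ and all waves of higher index are supported in the region $|y|\le\rho_n$ of the $n$-th configuration. The wave $\hat u_n$ is supported in $|y|\ge2\rho_n$. Because these supports are disjoint, the residual of
\[
u=u_0+\sum_{n\ge1}u_n'+\sum_{n\ge2}\hat u_n ,
\]
with the corresponding pressure, coincides on $[0,T_*)$ with
\[
f=\cR(u_0,p_0)+\sum_{n\ge1}\chi_nf_n'+\sum_{n\ge2}\chi_n\hat f_n .
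\]
The sums defining $u$ are finite on $[0,t]$ for each $t<T_*$, so $u$ is smooth there. By \eqref{fn} and \eqref{sum}, the series for $f$ converges in every $C^j$. As before, $u$ is bounded and $|\eta|\le\varepsilon$.

It suffices to consider $0<s\le1$. Since $T_n-r_n/2\le T_*\le T_n$, the interval $[T_n-r_n,T_*)$ has length at least $P_n^{-C}$. During this interval, on the region $|y-y_0|\le\rho_n$, the field $u$ is the flow of the $n$-th configuration plus $\hat u_n$. The left side of \eqref{lower} is at most $C|\zeta_t|^s\|u(t)\|_{H^s(\cD)}$. Therefore
\[
\|u(t)\|_{H^s(\cD)}\ge\exp\big(sP_n^{1/100}\big)\,P_n^{-\log P_n-C}\qquad\text{for } T_n-r_n\le t<T_* .
\]
The right side grows faster than any power of $P_n$, which proves \eqref{blow}.

Finally, let $u^\nu$ solve \eqref{ns} with the force $f$. For $t<T_*$,
\[
\frac{d}{dt}\|u^\nu-u\|_{L^2}^2\le2\|\nabla u\|_{L^\infty}\|u^\nu-u\|_{L^2}^2+2\nu\|\Delta u\|_{L^2}\|u^\nu-u\|_{L^2}.
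\]
So $u^\nu(t)\to u(t)$ in $L^2$ for every $t<T_*$. The last assertion follows from \eqref{blow}, the lower semicontinuity of the $H^s$ norm, and Fatou's lemma.
\end{proof}

\begin{rem}
By weak-strong uniqueness, every weak Euler solution with the force of Theorem \ref{thm2} which starts from rest and satisfies the energy inequality coincides with $u$ before $T_*$. For this force, therefore, no such solution on $[0,1]$ lies in the class $L^\infty_tH^1_{loc}$ used in \cite{JLNN}.
\end{rem}

Three questions remain. The first is whether the logarithmic factor in \eqref{main} can be removed. In our construction the force cancels the Reynolds stress of each wave, and this limits the amplitudes; a true anomaly would require that stress to act on the larger scales. The second is whether \eqref{main} holds for a force independent of $\nu$. The third is whether it holds with no force at all, for smooth initial data.

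\end{document}
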